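\documentclass{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\numberwithin{equation}{subsection}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{corollary}[subsection]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[subsection]{Definition}

\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cC}{\mathcal C}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cO}{\mathcal O}
\newcommand{\cS}{\mathcal S}
\newcommand{\cY}{\mathcal Y}
\newcommand{\lps}{[\![}
\newcommand{\rps}{]\!]}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Jac}{Jac}

\begin{document}
\title{Bad reduction of CM curves at ordinary primes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
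Let $C$ be a curve whose Jacobian has complex multiplication and has ordinary reduction at a place above $p\geq 37$. We prove that every node of the stable reduction of $C$ cuts off a curve of genus at most $3$, and that this bound is sharp. As an application, we bound the genus of the curves whose Jacobian is $p$-power isogenous to a power of a given CM elliptic curve which is ordinary at $p$. This is a case of a question of Ekedahl and Serre. The proof uses Serre--Tate theory and Clifford's theorem.
\end{abstract}

\maketitle

\section{Introduction}
Let $C$ be a smooth projective curve of genus $g\geq2$ over $\bar\Q_p$ whose Jacobian $J$ has complex multiplication. We call $C$ a \emph{CM curve}. Since $J$ has good reduction $\bar J$, the stable reduction $\bar C$ is a tree of smooth curves. Each node divides $\bar C$ into connected curves of genera $i\leq g-i$, and we call $i$ the \emph{type} of the node. If $\bar J$ is ordinary and $J$ is its canonical lift, there are no nodes, because a polarized decomposition of $\bar J$ would lift to $J$. An ordinary abelian variety has infinitely many other CM lifts, however, and for these nodes do occur. We determine the possible types.

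Dwork and Ogus \cite{DO}, and Oort and Sekiguchi \cite{OS}, showed that the canonical lift of an ordinary Jacobian need not be a Jacobian. The other CM lifts were studied by de Jong and Noot \cite{dJN}, who also found the first counterexamples to Coleman's conjecture \cite{Col} that each genus $g\geq4$ has only finitely many CM curves. Bad reduction of CM curves has been studied in genus $2$ and $3$, for example in \cite{GL} and \cite{BCL}. Our main result holds in every genus, and with no condition on the endomorphism ring or on the field of definition.

\begin{theorem}\label{thm:main}
Let $p\geq37$, and let $C$ be a CM curve over $\bar\Q_p$ whose Jacobian has ordinary reduction. Then every node of $\bar C$ has type at most $3$. Each type $i\in\{1,2,3\}$ occurs for some such curve whenever $p\equiv1 \bmod (2i+1)$.
\end{theorem}

Thus in every genus $g\geq8$, an ordinary stable curve of compact type with a node of type at least $4$ has no smooth CM lift, however ramified. The ordinarity hypothesis is needed: the CM curve $y^2=x^{3p}+1$ has three components of genus $(p-1)/2$ in its stable reduction.

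The closest result we know is over $\C$. In his recent preprint on the Coleman--Oort conjecture for $g\geq1000$, Chen \cite[\S\S3,\,6]{Che} restricts the singular fibres over a Shimura curve in the Torelli locus, starting from the fact that the periods across a node form a matrix of rank one. Theorem \ref{thm:main} concerns a single CM curve, which need not lie on any Shimura curve. Our substitute for the linearity of the period map is the observation that the valuations of $\zeta-1$, for $\zeta\in\mu_{p^\infty}$, form a geometric progression of ratio $p$.

We also bound the number of nodes on a component, and deduce that a CM curve of large genus keeps a large smooth component.

\begin{theorem}\label{thm:component}
Under the hypotheses of Theorem \ref{thm:main}, $\bar C$ has an irreducible component whose genus $h$ satisfies $g\leq\max(7h+3,\,6p)$.
\end{theorem}

Ekedahl and Serre \cite{ES} asked whether the curves whose Jacobian is isogenous to a product of elliptic curves have bounded genus. The case of $E^g$ with $E$ a CM elliptic curve is the one in which $C\times C$ has maximal Picard number \cite{Bea}. For powers of an elliptic curve, bounds are known over a fixed finite field \cite{Ser}, \cite{EHR}, and in non-isotrivial complex families \cite{Kuk}, \cite{LZ}. For CM elliptic curves, Chen, Lu and Zuo \cite{CLZ} bound the genus in terms of the degree of a number field over which the curve and the isogeny are defined. In the following theorem neither this degree nor the exponent of the kernel is bounded.

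\begin{theorem}\label{thm:ES}
Let $E$ be a CM elliptic curve over $\bar\Q$, let $p\geq37$ be a prime which splits in its CM field, and let $c\geq1$ be prime to $p$. Let $\bar E/\F_q$ be a model of the reduction of $E$ at a place above $p$, with $\bar E[c]\subset\bar E(\F_q)$. If a curve $C$ of genus $g$ admits an isogeny $E^g\to\Jac(C)$ whose kernel is killed by $cp^n$ for some $n$, then $g\leq12q^2$.
\end{theorem}

This does not settle the question of Ekedahl and Serre, even for a single $E$, since $q$ grows with the prime-to-$p$ part of the isogeny.

\textbf{Outline of the paper:} In \S\ref{sec:functions} we construct functions on an \'etale cover of the stable model whose monodromy consists of roots of unity, and use them to restrict the thicknesses of the nodes. In \S\ref{sec:clifford} we prove a Clifford inequality for those whose monodromy is small. Theorems \ref{thm:main} and \ref{thm:component} are proved in \S\ref{sec:nodes}, and Theorem \ref{thm:ES} in \S\ref{sec:ES}.

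\section{Multiplicative functions on the stable model}\label{sec:functions}

\subsection{} Let $\cO$ be the ring of integers of $\C_p$, let $k$ be its residue field, and let $\nu$ be the valuation with $\nu(p)=1$. Throughout, $p\geq37$, and $C$ is a CM curve whose Jacobian has ordinary reduction. Write $\cC$ for the stable model of $C$ over $\cO$, and $\cJ$ for the abelian scheme extending $J$. Put
\[
\cS=\{\nu(\zeta-1) : \zeta\in\mu_{p^\infty},\ \zeta\neq1\}=\Bigl\{\frac1{p^n(p-1)} : n\geq0\Bigr\}.
\]

Let $T$ be the dual tree of $\bar C$. A vertex $v$ corresponds to a smooth component $C_v$ of genus $g_v$. We call $v$ \emph{positive} if $g_v>0$, and \emph{rational} otherwise. By stability a rational vertex has valence at least $3$, so every leaf is positive. A node with equation $zz'=t$ gives an edge of length $\nu(t)$, and we write $d$ for the resulting metric on $T$. For a subtree $Z$ put $g(Z)=\sum_{v\in Z}g_v$.

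For an oriented edge $e\colon y\to w$, let $L(e)$ and $R(e)$ be the components of $T\smallsetminus e$ containing $y$ and $w$ respectively. Each contains a positive vertex. An edge \emph{follows} $e$ if it starts at $w$ and is not the reverse of $e$.

\begin{lemma}\label{lem:isogeny}
There are abelian schemes $\cJ'_v$ over $\cO$ and an \'etale isogeny $V\colon\prod_v\cJ'_v\to\cJ$ of $p$-power degree, whose reduction is a product of isogenies onto the factors of $\bar J=\prod_v\Jac(C_v)$.
\end{lemma}
\begin{proof}
As $J$ has CM, an open subgroup of inertia acts semisimply on $V_pJ$, so the connected--\'etale sequence splits up to isogeny. Its extension class is given by the Kummer classes of the Serre--Tate parameters, which are therefore roots of unity; see also \cite[\S3]{dJN}. Let $p^n$ kill them. The quotient $\cJ'=\cJ/\cJ[p^n]^0$ lifts $\bar J^{(p^n)}$, and its Serre--Tate parameters are the $p^n$-th powers of those of $\cJ$ \cite{Kat}. So $\cJ'$ is the canonical lift, which is the product of the canonical lifts of the $\Jac(C_v)^{(p^n)}$. Multiplication by $p^n$ induces an isogeny $V\colon\cJ'\to\cJ$ with kernel $\cJ[p^n]/\cJ[p^n]^0$, and $V$ reduces to the $n$-fold Verschiebung.
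\end{proof}

\subsection{}\label{ss:u} Since $\bar C$ has compact type, the Abel--Jacobi map extends to $\cC\to\cJ$. The induced map $C_w\to\Jac(C_v)$ is constant for $v\neq w$, and is an Abel--Jacobi map for $v=w$. Let $\cY\to\cC$ be the pullback of $V$. It is a finite \'etale cover with group $G=\ker V$, and it comes with maps $\alpha_v\colon\cY\to\cJ'_v$.

Fix a lift of the tree $T$ to the dual graph of $\cY_k$. This gives a component $Y_v$ above each $C_v$, and a \emph{chosen node} above each node of $\bar C$. Let $G_v$ be the stabilizer of $Y_v$. It is trivial if $v$ is rational. For a subtree $Z$, let $Y_Z$ be the connected component of the preimage of $\bigcup_{v\in Z}C_v$ which contains the $Y_v$ with $v\in Z$. Its stabilizer $G_Z$ is generated by the $G_v$ with $v\in Z$. Let $U_Z$ be the rigid space of points reducing into $Y_Z$. It is connected, and its ends are the open annuli above the edges leaving $Z$.

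The formal group of $\cJ'_v$ is a formal torus. Let $\Lambda_v$ be its character group, a free $\Z_p$-module of rank $g_v$, and put $\Lambda=\bigoplus_v\Lambda_v$. Suppose that $\lambda=(\lambda_v)\in\Lambda$ is supported outside $Z$. For $v\notin Z$ the map $\alpha_v$ contracts $Y_Z$ to a point, so after choosing $b_0\in U_Z$ we may define
\[
u_\lambda(b)=\prod_{v\notin Z}\lambda_v\bigl(\alpha_v(b)-\alpha_v(b_0)\bigr),\qquad b\in U_Z.
\]
This is an analytic function with $|u_\lambda-1|<1$. Up to a constant factor it is independent of $b_0$, compatible with shrinking $Z$, and multiplicative in $\lambda$. It is non-constant for $\lambda\neq0$, because $d\log u_\lambda$ is the pullback of a nonzero invariant differential on $J$.

An element $\sigma\in G_Z$ translates $\alpha_v$ by a point $\sigma_v$ of $p$-power order, which lies in the formal group if $v\notin Z$. Hence
\begin{equation}\label{eq:monodromy}
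\sigma u_\lambda=\lambda(\sigma)u_\lambda,\qquad \lambda(\sigma)=\prod_{v\notin Z}\lambda_v(\sigma_v)\in\mu_{p^\infty}.
\end{equation}
Finally, as $V$ is \'etale, the logarithmic differential of $\lambda\in\Lambda_v$ reduces to a regular differential $\omega_\lambda$ on $C_v$, and $\lambda\mapsto\omega_\lambda$ identifies $\Lambda_v\otimes k$ with $H^0(C_v,\Omega^1)$.

\subsection{}\label{ss:leading} Let $F$ be a non-constant analytic function on $U_Z$, and let $w\in Z$. We can write $F=c+\varpi h$ with $c,\varpi\in\C_p$, where $h$ has Gauss norm $1$ along $Y_w$ and its reduction $\bar h$ is not constant. Put $o_w(F)=\nu(\varpi)$, and call $\bar h$ the \emph{leading term} of $F$ at $w$. It is a rational function on $Y_w$, regular away from the nodes, and is well defined up to $\bar h\mapsto a\bar h+b$.

Let $e\colon y\to w$ have at least one end in $Z$. Write the chosen node as $zz'=t$, with $z$ a local parameter on $Y_y$, and expand $F=\sum a_iz^i$ on the corresponding annulus. The function
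\[
\rho\longmapsto\min_{i\neq0}\,\bigl(\nu(a_i)+i\rho\bigr),\qquad 0<\rho<d(y,w),
\]
is concave and piecewise linear, with nonzero integer slopes. We write $o_e(F)$ for its limit at $\rho=0$, and call the supremum of its slopes \emph{the slope of $F$ on $e$}. We use the following standard facts; see for example \cite[\S5]{BPR}.
\begin{enumerate}
\item If $y\in Z$, then $o_e(F)=o_y(F)$. If $\bar h$ is the leading term at $y$ and $P$ is the chosen node, the slope of $F$ on $e$ is the order of $\bar h$ at $P$ when $P$ is a pole, and the order of $\bar h-\bar h(P)$ otherwise.
\item If $w\in Z$, the limit at $\rho=d(y,w)$ is $o_w(F)$. The last slope is $i>0$ exactly when the leading term at $w$ has a pole of order $i$ at the chosen node.
\item On functions bounded by $1$ on the annulus, $F\mapsto\bar F=\sum_{i\geq0}\bar a_iz^i$ is a ring homomorphism to $k\lps z\rps$. If $\bar F$ is not constant, then $o_e(F)=0$, and the slope of $F$ on $e$ is the order of $\bar F-\bar a_0$.
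\end{enumerate}
For $\lambda\in\Lambda_y$ we have $d\log\bar u_\lambda=\omega_\lambda$ in (3). We abbreviate $o_w(u_\lambda)$ to $o_w(\lambda)$, and speak in the same way of $o_e(\lambda)$ and of the slopes and leading terms of $\lambda$.

\begin{lemma}\label{lem:poles}
Let $e\colon y\to w$, let $F$ be a non-constant function on $U_{R(e)}$, and let $\bar h$ be its leading term at $w$. Assume one of the following.
\begin{enumerate}
\item[(a)] $F=u_\lambda$, with $\lambda$ supported in $L(e)$.
\item[(b)] There is $m>o_w(F)$ with $\nu(\sigma F-F)\geq m$ on $U_{R(e)}$ for all $\sigma\in G_{R(e)}$.
\end{enumerate}
Then the poles of $\bar h$ are exactly the points above the node $e$. In case \textup{(b)}, $\bar h$ is a function on $C_w$. In case \textup{(a)}, for $\sigma\in G_w$ we have $\nu(\lambda(\sigma)-1)\geq o_w(\lambda)$, and $\sigma\bar h-\bar h$ is a constant, which is nonzero exactly when equality holds.
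\end{lemma}
\begin{proof}
In case (b) it is clear that $\bar h$ is $G_w$-invariant. In case (a), write $u_\lambda=c(1+\varpi h)$. Then \eqref{eq:monodromy} gives $\sigma h-\lambda(\sigma)h=(\lambda(\sigma)-1)/\varpi$, which proves the last assertion.

In both cases the set of poles is non-empty and $G_w$-stable. Suppose that there is a pole above an edge $e'\colon w\to w'$ following $e$. Then all slopes along $e'$ are negative, so $o_{w'}(F)<o_w(F)$, and the hypothesis holds for $e'$. But the leading term at $w'$ has no pole at the chosen node above $e'$. This is impossible, by induction on the number of vertices of $R(e)$.
\end{proof}

In particular, for nonzero $\lambda$ supported in $L(e)$, all slopes are at least $1$ on $e$ and on the edges of $R(e)$ oriented away from $y$.

\begin{lemma}\label{lem:slopeone}
Let $e\colon y\to w$, and let $x\in R(e)$ be such that no positive vertex lies strictly between $y$ and $x$. Suppose that $\lambda$ is supported in $L(e)$ and has slope $1$ on $e$. Then $o_x(\lambda)=o_e(\lambda)+d(y,x)$, and the leading term at $x$ has simple poles. If $x$ is positive, there is $\sigma\in G_x$, independent of $\lambda$, such that $\nu(\lambda(\sigma)-1)=o_x(\lambda)$. In particular $o_x(\lambda)\in\cS$.
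\end{lemma}
\begin{proof}
By concavity and Lemma \ref{lem:poles}, every slope along $e$ is $1$, so the leading term at $w$ has simple poles. If $w$ is rational, this leading term has degree $1$, and $\lambda$ has slope $1$ on each following edge. The first assertion follows by induction.

Consider the functions $f$ on $Y_x$ which have at most simple poles above the node in the direction of $y$, have no other poles, and satisfy $\sigma f-f\in k$ for all $\sigma\in G_x$. Modulo constants, $f$ is determined by its polar part at one point, so these functions form a space of dimension at most $1$. If $x$ is positive, a non-constant one is not $G_x$-invariant, since $C_x$ has no function of degree $1$. Choose $\sigma$ moving it, and apply Lemma \ref{lem:poles}.
\end{proof}

\subsection{}\label{ss:lambdaP} Let $P$ be a node on $C_y$. Choose a positive vertex $x$ nearest to $y$ among those in the direction of $P$, and put $\delta(P)=d(x,y)$. The canonical system of $C_x$ has no base points, so there is $\lambda_P\in\Lambda_x$ such that $\omega_{\lambda_P}$ does not vanish at the node in the direction of $y$. By Lemma \ref{lem:slopeone}, $o_y(\lambda_P)=\delta(P)$, and the leading term $h_P$ of $\lambda_P$ at $y$ has simple poles above $P$ and no other poles.

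\begin{corollary}\label{cor:gap}
\begin{enumerate}
\item If $v\neq x$ are positive vertices and $j-1$ positive vertices lie strictly between them, then $d(v,x)$ is a sum of $j$ elements of $\cS$.
\item In this situation, if $\zeta\in\mu_{p^\infty}$ and $\nu(\zeta-1)>d(v,x)$, then $\nu(\zeta-1)\geq p\,d(v,x)/j$.
\item Let $\lambda,\mu$ be linearly independent characters supported in $L(e)$, both of slope $1$ on $e$, with $o_e(\lambda)=o_e(\mu)$. There is an integer $a$ prime to $p$ such that $\lambda-a\mu$ has slope at least $2$ on $e$ whenever $o_e(\lambda-a\mu)=o_e(\lambda)$.
\end{enumerate}
\end{corollary}
\begin{proof}
For (1) we may assume $j=1$. Apply Lemma \ref{lem:slopeone} to $\lambda\in\Lambda_v$ such that $\omega_\lambda$ does not vanish at the node in the direction of $x$. In (2), $\nu(\zeta-1)$ exceeds the largest of the $j$ summands, so it is at least $p$ times that summand.

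For (3), take a positive vertex $x$ and $\sigma\in G_x$ as in Lemma \ref{lem:slopeone}. The roots of unity $\lambda(\sigma)$ and $\mu(\sigma)$ have the same order, so $(\lambda-a\mu)(\sigma)=1$ for some $a$ prime to $p$. By the same lemma, $\lambda-a\mu$ cannot have slope $1$.
\end{proof}

\section{A Clifford inequality}\label{sec:clifford}

\subsection{} Let $e\colon y\to w$, and let $Z\subset R(e)$ be a subtree containing $w$. A non-constant function on $U_{R(e)}$ \emph{descends along $Z$} if, for every $x\in Z$, its leading term at $x$ is a function on $C_x$ whose only pole is the node in the direction of $y$. The next lemma is a form of Clifford's theorem for limit linear series \cite{EH}, \cite{AB}.

\begin{lemma}\label{lem:clifford}
Let $W$ be a $\C_p$-vector space of functions on $U_{R(e)}$, of dimension $r\geq1$. Suppose that every nonzero element of $W$ is non-constant, descends along $Z$, and has slope at most $n$ on $e$. Then $n\geq r+\min(r,g(Z))$.
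\end{lemma}
\begin{proof}
We use induction on the number of vertices of $Z$. Let $P\in C_w$ be the node $e$. The space $W\oplus\C_p$ has an orthonormal basis for the Gauss norm along $Y_w$, so it reduces to a subspace $\bar W\subset H^0(C_w,\cO(nP))$ of dimension $r+1$.

Let $Z_i$ be the components of $Z\smallsetminus\{w\}$, attached at the nodes $Q_i$, and let $0=a_0<a_1<\dots<a_r$ be the orders of vanishing of $\bar W$ at one $Q_i$. Lifting functions of orders $a_1,\dots,a_j$ gives a $j$-dimensional subspace of $W$ whose nonzero elements have slope at most $a_j$ on the edge $Q_i$. By induction, $a_j\geq2j$ for $j\leq\min(r,g(Z_i))$. For such $j$, vanishing to order $2j$ at $Q_i$ therefore imposes at most $j$ conditions on $\bar W$.

We may assume $n<2r$. Choose integers $0\leq j_i\leq g(Z_i)$ with sum $s=\min(r,\sum g(Z_i))$, and put $D=nP-2\sum j_iQ_i$. Then
\[
h^0(D)\geq r-s+1,\qquad \deg D=n-2s<2(r-s).
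\]
This rules out $s=r$, so $s=g(Z)-g_w$. By Clifford's theorem $D$ is not special. Riemann--Roch now gives $r-s+1\leq n-2s+1-g_w$, that is, $n\geq r+g(Z)$.
\end{proof}

\begin{defn}\label{def:good}
Let $e\colon y\to w$. A nonzero character $\lambda$ supported in $L(e)$ is \emph{good of depth $j$ on $e$} if the following hold.
\begin{enumerate}
\item Either $\lambda_y=0$, or $\lambda\in\Lambda_y\smallsetminus p\Lambda_y$.
\item There is a positive vertex $v\in L(e)$ such that the path from $v$ to $y$ contains at most $j$ positive vertices other than $v$, and
\[
o_e(\lambda)\leq3\,d(v,y),\qquad o_w(\lambda)>d(v,w).
\]
\end{enumerate}
\end{defn}

\subsection{} Let $\lambda$ be good on $e$. Put $F_\lambda=(u_\lambda-a_0)/\varpi$, where $a_0$ is the constant term of $u_\lambda$ on the chosen annulus and $\nu(\varpi)=o_e(\lambda)$. Then $F_\lambda$ is bounded by $1$ on this annulus. By condition (1), its reduction $f_\lambda\in zk\lps z\rps$ is nonzero, and the order of $f_\lambda$ is the slope of $\lambda$ on $e$. Let $A_j(e)\subset k\lps z\rps$ be the $k$-algebra generated by the $f_\lambda$ with $\lambda$ good of depth $j$.

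\begin{proposition}\label{prop:clifford}
Suppose that $A_j(e)$ contains elements of $r\geq1$ distinct orders in $\{1,\dots,n\}$, and that $p>(j+r)\max(n,3)$. Then
\[
n\geq r+\min\bigl(r,\,g(R(e))\bigr).
\]
Moreover, if $\lambda$ is good of depth $j$ and has slope at most $n$ on $e$, its leading term at $w$ is a function on $C_w$.
\end{proposition}
\begin{proof}
Let $Z$ be the set of $x\in R(e)$ such that fewer than $r$ positive vertices lie strictly between $y$ and $x$. Then $\min(r,g(Z))=\min(r,g(R(e)))$.

Let $\lambda$ be good of depth $j$, with $v$ as in Definition \ref{def:good}. Since all slopes are at least $1$, we have $o_x(\lambda)>d(v,x)$ and $o_x(\lambda)>o_e(\lambda)$ for all $x\in R(e)$. By the second inequality, Lemma \ref{lem:poles} and \eqref{eq:monodromy}, $F_\lambda$ is bounded by $1$ on every annulus of $U_{R(e)}$ above $e$. By the maximum principle it is bounded by $1$ on $U_{R(e)}$.

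Fix $x\in Z$. Let $e'$ be the last edge of the path from $y$ to $x$, and let $x'$ be a positive vertex of $R(e')$ nearest to $x$. By the first inequality and Lemma \ref{lem:poles}, every $\sigma\in G_{R(e')}$ satisfies $\nu(\lambda(\sigma)-1)>d(v,x')$. The path from $v$ to $x'$ contains at most $j+r$ positive vertices other than $v$. Hence Corollary \ref{cor:gap}(2) gives
\begin{equation}\label{eq:precision}
\nu(\sigma F_\lambda-F_\lambda)=\nu(\lambda(\sigma)-1)-o_e(\lambda)\geq\frac{p\,d(v,x)}{j+r}-3\,d(v,y)>n\,d(y,x).
\end{equation}

Let $H$ be a polynomial over $\cO$ in the $F_\lambda$ whose reduction has order in $\{1,\dots,n\}$. Then $\nu(\sigma H-H)$ is also bounded below by a constant greater than $n\,d(y,x)$. We claim that $H$ descends along $Z$. We have $o_e(H)=0$, and $H$ has slope at most $n$ on $e$. Suppose that $H$ has slope at most $n$ on every edge from $y$ to $x$. Then $o_x(H)\leq n\,d(y,x)$, so Lemma \ref{lem:poles}(b) applies to $e'$. The leading term at $x$ is thus a function on $C_x$ with a single pole, of order at most $n$. In particular $H$ has slope at most $n$ on the edges following $e'$, and the claim follows by induction.

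Taking $H=F_\lambda$ gives the last assertion. For the first, lift the given $r$ elements of $A_j(e)$ to polynomials in the $F_\lambda$, and let $W$ be their $\C_p$-span. Every nonzero element of $W$ is a multiple of a function $H$ as above, so Lemma \ref{lem:clifford} applies.
\end{proof}

\section{Nodes of CM curves}\label{sec:nodes}

\subsection{} We now construct good characters. Let $e\colon y\to w$ with $y$ positive, and let $P\in C_y$ be the corresponding node. Let $C_y^\circ$ be the curve obtained from $C_y$ by making an ordinary cusp at each of the other nodes. Its arithmetic genus $\gamma(e)$ is the sum of $g_y$ and the number of these nodes.

The pole orders at $P$ of the regular functions on $C_y^\circ\smallsetminus\{P\}$ form a semigroup which omits exactly $\gamma(e)$ positive integers. We call these the \emph{gaps of $e$}. An integer $\tau$ is a gap if and only if some section of the dualizing sheaf of $C_y^\circ$ has order $\tau-1$ at $P$. These sections are the differentials on $C_y$ with at most double poles, without residue, at the other nodes. The first gap is $1$, and if $\gamma(e)\geq2$ the second is $2$ or $3$.

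\begin{lemma}\label{lem:positive}
Let $e\colon y\to w$ with $y$ positive.
\begin{enumerate}
\item The valence of $y$ is at most $2g_y+1$.
\item Every gap $\tau$ of $e$ with $2\leq\tau<p$ is the order of an element of $A_1(e)$.
\item If $\gamma(e)\geq2$, the second gap is the slope of a good character of depth $1$ on $e$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $Q\neq P$ be another node on $C_y$, and consider $\lambda_Q$ from \ref{ss:lambdaP}. By Lemma \ref{lem:poles}, $dh_Q$ is a differential on $C_y$ whose only pole is a double pole at $Q$. If $\lambda_Q$ had slope $1$ on $e$, Lemma \ref{lem:slopeone} would give $\delta(Q)+\delta(P)\in\cS$. This is impossible, since both summands lie in $\cS$. So the slope is at least $2$, and $\lambda_Q$ is good of depth $1$. It also follows that $dh_Q$ vanishes at every node other than $Q$. As it has $2g_y$ zeros, this proves (1).

Choose a basis $\lambda_1,\dots,\lambda_{g_y}$ of $\Lambda_y$ with $\omega_{\lambda_1}(P)\neq0$. By Corollary \ref{cor:gap}(3), after subtracting multiples of $\lambda_1$ we may assume that $\lambda_i$ has slope at least $2$ on $e$ for $i\geq2$. These $\lambda_i$ are good of depth $0$, and $\omega_{\lambda_i}(P)=0$. Hence the $\omega_{\lambda_i}$ with $i\geq2$, together with the $dh_Q$, span the sections of the dualizing sheaf which vanish at $P$.

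Up to scalars, $dh_Q=df_{\lambda_Q}$, and $\omega_{\lambda_i}\equiv d\,\ell(f_{\lambda_i})$ modulo $z^{p-1}dz$, where $\ell(X)=\sum_{m=1}^{p-1}(-1)^{m-1}X^m/m$ and we normalize $F_{\lambda_i}$ with $\varpi=1$. Now if $f\in zk\lps z\rps$ and $df$ has order $\tau-1$ with $\tau<p$, then $f$ has order $\tau$. This proves (2). For (3), note that one of the spanning differentials has the least order at $P$.
\end{proof}

\begin{lemma}\label{lem:rational}
Let $y$ be rational. Then $\delta$ attains its minimum on $C_y$ at two distinct nodes $P_1,P_2$. Every edge leaving $y$ at a node other than $P_1,P_2$ carries a good character of depth $0$ and slope $2$. The valence of $y$ is at most $2p$.
\end{lemma}
\begin{proof}
Let $\delta_1\leq\delta_2\leq\delta_3$ be the three smallest values of $\delta$. By Corollary \ref{cor:gap}(1), $\delta_1+\delta_3$ and $\delta_2+\delta_3$ lie in $\cS$. Their ratio is less than $2$, so $\delta_1=\delta_2$.

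Let $e$ leave $y$ at $P\neq P_1,P_2$. Both $\lambda_{P_1}$ and $\lambda_{P_2}$ have slope $1$ on $e$. Write $u_{\lambda_{P_i}}=c_i(1+\varpi h_i)$ with the same $\varpi$. For $a$ prime to $p$, the character $\lambda=\lambda_{P_1}-a\lambda_{P_2}$ has $o_y(\lambda)=\delta_1$, and its leading term $\bar h_1-a\bar h_2$ has degree $2$. By Corollary \ref{cor:gap}(3), some such $\lambda$ has slope $2$ on $e$, and it is then good of depth $0$. Finally, $P$ is one of the two ramification points of $\bar h_1-a\bar h_2$ for some $a\in\F_p^\times$, so there are at most $2(p-1)$ such nodes $P$.
\end{proof}

\begin{corollary}\label{cor:orient}
An edge of $T$ whose two sides have genus at least $2$ has an orientation on which there is a good character of depth $1$ and slope at most $3$.
\end{corollary}
\begin{proof}
Orient the edge as $e\colon y\to w$, so that $y$ is at least as close as $w$ to the set of positive vertices. If $y$ is positive then $\gamma(e)\geq2$, and Lemma \ref{lem:positive}(3) applies. If $y$ is rational then $\delta$ does not attain its minimum at $e$, and Lemma \ref{lem:rational} applies.
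\end{proof}

\begin{lemma}\label{lem:pass}
Let $\lambda$ be good of depth $j\leq2$ on $e\colon y\to w$, with slope at most $3$. Then its leading term at $w$ is a function $f$ on $C_w$, of degree at most this slope. On each edge $e'$ following $e$, $\lambda$ is good of depth $j+1$, and $f$ is ramified at $e'$. If $f$ is totally ramified at $e'$, then $w$ is positive and $g(R(e'))=1$.
\end{lemma}
\begin{proof}
The first assertion follows from Proposition \ref{prop:clifford}, with $r=1$ and $n=3$. With $v$ as in Definition \ref{def:good} we have $d(v,w)<o_w(\lambda)\leq3\,d(v,w)$, so $\lambda$ is good of depth $j+1$ on $e'$. Proposition \ref{prop:clifford} with $r=n=1$ shows that its slope on $e'$ is not $1$. So $f$ is ramified at $e'$.

Let $P,Q\in C_w$ be the nodes $e,e'$, let $s\in\{2,3\}$ be the degree of $f$, and suppose that $f-f(Q)$ has divisor $s(Q-P)$. If $w$ were rational, $f$ would be unramified at a third node. So $w$ is positive, and $\gamma(e')\geq2$. The function $1/(f-f(Q))$ is ramified at every node of $C_w$, so $s$ is not a gap of $e'$. The second gap of $e'$ is therefore the other element of $\{2,3\}$. As $\lambda$ has slope $s$ on $e'$, Lemma \ref{lem:positive} shows that $A_3(e')$ contains elements of orders $2$ and $3$. Proposition \ref{prop:clifford}, with $r=2$ and $n=3$, gives $g(R(e'))\leq1$.
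\end{proof}

\subsection{} Call one side of an edge a \emph{bouquet} if the vertex on that side of the edge is positive, and all the other vertices on that side are leaves of genus $1$ adjacent to it. By stability, a side of genus $1$ is a single vertex, and hence a bouquet. If $L(e)$ is a bouquet, then $\gamma(e)=g(L(e))$.

\begin{proposition}\label{prop:bouquet}
\begin{enumerate}
\item Suppose that $e\colon y\to w$ carries a good character of depth $1$ and slope at most $3$. Then $R(e')$ is a bouquet for every $e'$ following $e$. If $w$ is rational, there are at most two such edges.
\item If $L(e)$ is a bouquet of genus at least $4$, then $g(R(e))\leq3$.
\end{enumerate}
\end{proposition}
\begin{proof}
(1) Let $f$ be as in Lemma \ref{lem:pass}. If $w$ is rational, $f$ is a polynomial of degree at most $3$, and has at most two finite ramification points. Let $e'\colon w\to w'$ follow $e$, with $g(R(e'))\geq2$. Then $f$ is ramified, but not totally ramified, at $e'$. So the character is good of depth $2$ and slope $2$ on $e'$. Apply Lemma \ref{lem:pass} to $e'$. The leading term at $w'$ has degree at most $2$, so it is totally ramified at every edge following $e'$. Hence each of these edges cuts off genus $1$. Also $w'$ is positive, by the lemma if there is such an edge, and by stability if there is none.

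(2) The edge $e$ has at least four gaps. If $2$ is not a gap, then $3,5,7$ are gaps, and by Lemma \ref{lem:positive}(2) the algebra $A_1(e)$ contains elements of orders $3,5,6,7$. Suppose that $2$ is a gap. The semigroup generated by $3,5,7$ omits only three positive integers, so one of $3,5,7$ is also a gap. Then $A_1(e)$ contains elements of that order and of orders $2,4,6$. In either case Proposition \ref{prop:clifford} applies with $j=1$, $r=4$ and $n=7$, because $p>35$. It gives $\min(4,g(R(e)))\leq3$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Suppose that both sides of an edge have genus at least $4$, and orient it as $e\colon y\to w$ using Corollary \ref{cor:orient}. By Proposition \ref{prop:bouquet}(2), applied to $e$ or its reverse, it suffices for a contradiction to show that one of the sides is a bouquet.

Suppose first that $g(R(e'))=1$ for all $e'$ following $e$. If $w$ were rational, Proposition \ref{prop:bouquet}(1) would give $g(R(e))\leq2$. So $w$ is positive, and $R(e)$ is a bouquet.

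Otherwise some $R(e')$ has genus at least $2$, and it is a bouquet by Proposition \ref{prop:bouquet}(1). By Lemma \ref{lem:positive}(3), the reverse of $e'$ carries a good character of depth $1$ and slope at most $3$. The reverse of $e$ follows it, so $L(e)$ is a bouquet by Proposition \ref{prop:bouquet}(1). This proves the bound.

It remains to give the examples. For $i=1$, lift a polarized product of two ordinary elliptic curves with diagonal Serre--Tate parameters $1$ and off-diagonal parameter a primitive $p$-th root of unity. The lift has CM. It is not a polarized product, because the decomposition of the special fibre is unique and does not lift. It is therefore the Jacobian of a smooth curve of genus $2$, whose reduction has a node of type $1$.

Let $i\in\{2,3\}$ and $m=2i+1$. The Jacobians of the curves $y^m=x(x-1)(x-t)$ are dense in a Shimura curve $S$ in the moduli space of principally polarized abelian varieties of dimension $2i$ \cite{dJN}. As $t\to0$ these curves degenerate to the union of $y^m=x^2(x-1)$ and $y^m=x(x-1)$, meeting at one point. Both are quotients of genus $i$ of the Fermat curve of degree $m$, and have good ordinary reduction when $p\equiv1\bmod m$. By Noot's theorem \cite{Noo}, the formal completion of the closure of $S$ at the resulting ordinary point is a finite union of torsion translates of one-dimensional formal subtori of the Serre--Tate torus. It thus contains infinitely many CM points, and all but finitely many of these are Jacobians of smooth curves. The reduction of each is a polarized product of two Jacobians of dimension $i$, so the stable reduction of the curve has a node of type $i$.
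\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:component}]
Choose a vertex $v$ such that every component of $T\smallsetminus\{v\}$ has genus at most $g/2$, and put $h=g_v$. By Theorem \ref{thm:main}, these components have genus at most $3$. By Lemmas \ref{lem:positive} and \ref{lem:rational}, there are at most $2h+1$ of them if $h>0$, and at most $2p$ if $h=0$. Hence $g\leq7h+3$ or $g\leq6p$.
\end{proof}

\section{Jacobians isogenous to a power of a CM elliptic curve}\label{sec:ES}

\subsection{} Keep the notation of Theorem \ref{thm:ES}. The curve $\bar E$ is ordinary, since $p$ splits in the CM field. Although the abelian varieties in the theorem are defined over number fields of unbounded degree, their reductions all descend to $\F_q$. Kisin, Lam, Shankar and Srinivasan \cite{KLSS} use descent to a fixed finite field to prove finiteness theorems for reductions of isogeny classes. The case we need is elementary.

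\begin{lemma}\label{lem:descent}
Let $B$ be the quotient of $\bar E_k^g$ by a finite subgroup scheme $H$ killed by $cp^n$. Then $B$ has a model over $\F_q$ which is isogenous to $\bar E^g$, and over which all endomorphisms and polarizations of $B$ are defined.
\end{lemma}
\begin{proof}
The group $H$ is the product of its prime-to-$p$ part, its \'etale $p$-part and its multiplicative $p$-part. The Galois group of $\F_q$ acts trivially on $\bar E^g[c]$. It acts by scalars on $\bar E^g[p^n](k)$, and on the character group of $\bar E^g[p^n]^0$. So $H$ descends to $\F_q$. The remaining assertions hold because every endomorphism of the ordinary curve $\bar E_k$ is defined over $\F_q$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:ES}]
We may assume $g\geq2$. The curve $C$ is a CM curve, and its Jacobian has ordinary reduction $\bar J$ at the chosen place. Let $C_0$ be the component of $\bar C$ given by Theorem \ref{thm:component}, and let $h$ be its genus. As $q\geq p$, we may assume $h\geq2$.

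By Lemma \ref{lem:descent}, the polarized factor $\Jac(C_0)$ of $\bar J$ has a model over $\F_q$ isogenous to $\bar E^h$. By Torelli's theorem, in the form given in Serre's appendix to \cite{Lau}, $C_0$ has a model over $\F_q$ whose Jacobian is this model or its quadratic twist. Its Frobenius eigenvalues are therefore $\sqrt q\,e^{\pm i\theta}$ for a single $\theta$, each with multiplicity $h$.

We conclude by counting points, as in \cite{EHR}. By Dirichlet's approximation theorem there is $1\leq m\leq4$ with $\cos m\theta\geq\cos(2\pi/5)$. Then
\[
0\leq\#C_0(\F_{q^m})=q^m+1-2hq^{m/2}\cos m\theta
\]
gives $h\leq1.62\,(q^2+1)$. Since $q\geq37$, it follows that $g\leq\max(7h+3,6p)\leq12q^2$.
\end{proof}

\end{document}
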